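\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{THM}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\gain}{\mathrm{gain}}
\newcommand{\In}{\mathrm{in}}
\newcommand{\Out}{\mathrm{out}}
\newcommand{\acc}{\mathrm{acc}}
\newcommand{\net}{\mathrm{net}}
\newcommand{\norm}[1]{\left\|#1\right\|}

\title{\textbf{Lower Bounds for General Quantum Circuits}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the number of two-qubit gates that a bounded-error quantum circuit needs to compute an explicit Boolean function, with no restriction on depth, geometry, gate set or ancillas. A function that depends on all of its $n$ input bits needs $n-1$ gates. To our knowledge, no bound of the form $(1+\Omega(1))n$ was known for any function computable in polynomial time.

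Our main result is a polynomial-time computable function that needs $\frac{11}{4}n-O(n/\log n)$ gates. The bound holds even if the circuit receives free copies of its input and an arbitrary advice state, and only has to be correct with probability $1/2+1/n$.

The function is the indicator of the union of the kernels of a linear quantum-proof extractor. We show that, however its input is divided between two parties, one of them must send enough qubits to reveal almost all of its share. This also gives an explicit function on $n+n$ bits whose bounded-error quantum communication complexity without prior entanglement is $n-o(n)$. The rank and discrepancy methods stop at about $n/2$.
\end{abstract}

\section{Introduction}
The number of gates is the most basic measure of the cost of a quantum computation. Almost every Boolean function on $n$ bits needs $\Omega(2^n/n)$ gates, even when arbitrary two-qubit gates are allowed~\cite{BP23}. As in the classical setting, the challenge is to prove a lower bound for an \emph{explicit} function, by which we mean a function computable in deterministic polynomial time.

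We work with the following generous model of a circuit.
\begin{definition}\label{def:circuit}
A \emph{quantum circuit} with input $z\in\F^n$ is a directed acyclic multigraph whose edges, called wires, each carry one qubit. It has three kinds of vertices, all of arbitrary out-degree.
\begin{itemize}
\item There are $n$ \emph{input vertices} of in-degree zero. The $i$-th one prepares on its outgoing wires a state that depends only on $z_i$.
\item There is one \emph{advice vertex} of in-degree zero, which prepares an arbitrary fixed state.
\item Every other vertex is a \emph{gate}. It has in-degree two, and applies an arbitrary quantum channel from its incoming qubits to its outgoing qubits.
\end{itemize}
Exactly one wire has no head, and measuring it gives the output. The \emph{size} of the circuit is the number of gates. The circuit computes $f$ with \emph{advantage} $\gamma$ if for every $z$ it outputs $f(z)$ with probability at least $1/2+\gamma$.
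\end{definition}
An ordinary circuit with $s$ two-qubit unitaries, and any number of one-qubit unitaries and ancillas, has size $s$ in this sense. The ancillas come from the advice vertex, and each one-qubit operation, including the discarding of a qubit, is absorbed into the preceding vertex. Boolean circuits of fan-in two and unbounded fan-out are another special case.

Lower bounds for deterministic Boolean circuits have a long history. Blum~\cite{Blu84} proved a bound of $3n-o(n)$. Later work reached $3.1n-o(n)$~\cite{LY22} and then $4n-O(\log n)$~\cite{MS26}. McGuire, Schlesinger and Williams~\cite{MSW26} obtained $4.5624n$ by combining cutwidth bounds for cubic graphs with sumset extractors. Very recently, a theorem announced in~\cite{Ope26} was reported to imply a slightly superlinear bound for element distinctness (see the account in~\cite{BCK26}). No known simulation carries these bounds over to bounded-error quantum circuits. Gate elimination does not apply directly either, because fixing one input of a two-qubit gate leaves an operation that can still entangle its two outputs.

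Superlinear lower bounds for quantum circuits are known when the underlying graph is restricted. Yao~\cite{Yao93} showed that majority has no quantum formula of linear size. Roychowdhury and Vatan~\cite{RV01} proved an almost quadratic bound for quantum formulas, and de Oliveira Oliveira~\cite{Oli16} proved one for circuits of constant treewidth. For general circuits, connecting $n$ inputs to the output takes $n-1$ gates, and we know of no earlier work that improves the leading constant for an explicit Boolean function.

We show that the constant can be raised from $1$ to $11/4$.
\begin{THM}\label{thm:circuit}
There is an explicit function $f:\F^n\to\{0,1\}$ such that every quantum circuit that computes $f$ with advantage $1/n$ has size at least $\frac{11}{4}n-O(n/\log n)$.
\end{THM}

\subsection{Quantum Communication without Entanglement}
Theorem~\ref{thm:circuit} rests on a communication lower bound in which the leading constant matters. Suppose that Alice and Bob hold $n$ bits each. With prior entanglement, superdense coding~\cite{BW92} lets Bob compute any function after receiving $\lceil n/2\rceil$ qubits. This is optimal for inner product up to an additive constant~\cite{CDNT98,NS06}. Without prior entanglement the trivial protocol uses $n$ qubits. However, a method that also applies to entangled protocols, such as discrepancy, cannot prove more than $\lceil n/2\rceil$. The approximate rank bound has the same limit, since it equals half the logarithm of a rank. As far as we know, no explicit function was known to need $(1/2+\Omega(1))n$ qubits in two-way protocols with bounded error. We obtain the optimal constant.
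\begin{THM}\label{thm:comm}
Let $f$ be the function in Theorem~\ref{thm:circuit}, and let Alice and Bob hold $x,y\in\F^n$. Every quantum protocol without prior entanglement that computes $f(x+y)$ with advantage $1/n$ exchanges at least $n-O(n^{1/4})$ qubits.
\end{THM}
For circuits we need a stronger version, in which the two inputs may have very different lengths and the two directions of communication are counted separately. It appears as Lemma~\ref{lemma:main}.

\subsection{Open Problems}
The main remaining question is whether some explicit function needs bounded-error quantum circuits of superlinear size. A more modest goal is to improve the constant $11/4$. Our counting argument only uses sets that contain $O(\sqrt n)$ inputs, while Lemma~\ref{lemma:main} applies to sets of any size. Can the methods used for cutwidth in~\cite{MSW26,Gas26} take advantage of larger sets?

\section{Overview of Proofs}
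This section describes the ideas informally and points out where they come from.

\subsection{The Hard Function}
Let $L_1,\dots,L_D$ be the linear maps given by the seeds of a linear strong extractor, where $D$ is polynomial in $n$. We set $f(z)=1$ if $L_iz=0$ for some $i$. The output length of the extractor is much larger than $\log D$, so $f$ is zero on almost all inputs. By linearity,
$$f(x+y)=1\iff L_ix=L_iy\text{ for some }i.$$
Splitting the output of a linear extractor into two independent shares is a familiar device in the study of sumset sources~\cite{CL16,CL22}. Wigderson and Zuckerman~\cite{WZ99} built expanders by similarly joining two strings that share a neighbor in an extractor graph. Unions of subspaces were studied as communication problems in~\cite{CMS20,CGS21}.

Suppose that throughout a protocol, each party's input keeps $k$ bits of min-entropy given the other party's qubits. If the extractor is quantum-proof, then for a typical $i$, Bob never learns anything noticeable about $L_ix$, and Alice never learns anything noticeable about $L_iy$. The quantum cut-and-paste argument~\cite{JRS03,NT17} then shows that the protocol cannot tell whether these two strings are equal or independent. So it cannot compute $f$.

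This outline follows the quantum lower bounds for the sink function by Anshu, Boddu and Touchette~\cite{ABT19} and by Sinha and de Wolf~\cite{SW19}. Those proofs find a good $i$ with a Shearer-type inequality, and they lose a polynomial factor because errors add up over the rounds. An extractor can have error $n^{-5}$ even when only $k\approx n^{1/4}$ bits of entropy remain. The rounds then cost us nothing in the leading term.

\subsection{Reduction from Circuits to Protocols}
As in~\cite{MSW26}, we turn a cut of the circuit into an upper bound on communication. Our cut is very unbalanced. Consider the \emph{prefix} formed by the inputs, the advice and the first $t$ gates. Suppose that it contains a small set $R$ whose wires to the rest of the prefix are too few to reveal the inputs in $R$. Bob simulates $R$ and all gates after the prefix, and Alice simulates everything else. Bob's inputs then stay hidden from Alice, so Alice must reveal almost all of hers. It follows that $n-o(n)$ wires leave the prefix, and merging them into one output takes $n-o(n)$ more gates.

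For example, if $t$ is a little smaller than $n$, then the prefix has many connected components, and $R$ can be a union of small ones. This already gives $2n-o(n)$. For Theorem~\ref{thm:circuit} we must find $R$ when $t$ is almost $7n/4$.

\subsection{Bottlenecks in Small Circuits}
Let $\In(R)$ and $\Out(R)$ count the wires of the prefix that enter and leave $R$. The number of bits that can escape from $R$ is at most $2\,\Out(R)$. It is also at most $\In(R)+\Out(R)$, because any entanglement used for superdense coding has to be distributed first. We average the two bounds, and look for a set that contains more than $(\In(R)+3\,\Out(R))/2$ inputs.

When $R$ is a tree, this condition says that a certain sum of vertex weights exceeds $4$. We search for such a tree with the usual max-sum message-passing recursion. If the search fails, then all messages stay in $\{0,\dots,4\}$. On the other hand, we show that the sum of $\lfloor 3m/2\rfloor$ over all messages $m$ grows by at least $14n-8t-o(n)$ in each iteration. Since this sum is $O(n)$, we get $t\ge 7n/4-o(n)$.

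\paragraph{Organization.} Section~\ref{sec:prelim} collects definitions and known tools. Section~\ref{sec:circuits} states our two main lemmas and derives Theorems~\ref{thm:circuit} and~\ref{thm:comm} from them. The lemma on protocols is proved in Section~\ref{sec:protocols}, and the lemma on graphs in Section~\ref{sec:graphs}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notations}
Logarithms are in base $2$ unless a base is shown. Throughout, $n$ is sufficiently large and
$$k:=\lceil n^{1/4}\rceil .$$
We write $\norm{\cdot}$ for the Euclidean norm and $\norm{\cdot}_1$ for the trace norm. For vectors, $\psi\approx_h\psi'$ means $\norm{\psi-\psi'}\le h$. For operators, $\rho\preceq\sigma$ means that $\sigma-\rho$ is positive semidefinite. Expectations over finite sets are uniform.

\subsection{Distance between Quantum States}
Quantum channels do not increase the trace distance between two states. If $\psi\approx_h\psi'$ are unit vectors, then the probabilities that a measurement accepts them differ by at most $h$. The next fact combines Uhlmann's theorem with an inequality of Fuchs and van de Graaf.
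\begin{lemma}[\cite{Uhl76,FG99}]\label{lemma:uhlmann}
Let $\psi,\psi'$ be pure states of a bipartite system, with reduced states $\beta,\beta'$ on the second part. There is a unitary $A$ on the first part such that $\norm{A\psi-\psi'}\le\norm{\beta-\beta'}_1^{1/2}$.
\end{lemma}

\subsection{Quantum Protocols}
Let $U,V$ be subspaces of $\F^n$. In a \emph{protocol}, Alice holds $x\in U$ in a register $X$, and Bob holds $y\in V$ in a register $Y$. Each party also has work qubits in the state $|0\rangle$. In each of $T$ rounds, both parties apply unitaries to their own work qubits, controlled by their input registers. In every round except the last, one party then sends one work qubit to the other. The order of the senders is fixed in advance. After round $T$, Bob measures a work qubit to get the output. Advantage is defined as for circuits. By \emph{time $j$} we mean the moment in round $j$ just after the unitaries.

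We will also run protocols with $X$ and $Y$ in superposition. Since these registers are only used as controls, measuring any function of them in the computational basis commutes with the protocol.

\begin{definition}
Suppose that Alice sends $a$ qubits in total, and that Bob sends $b'$ qubits before her last one (with $b'=0$ if $a=0$). The \emph{leakage} of Alice is $\lambda_A:=\min(2a,\,a+b')$. The leakage $\lambda_B$ of Bob is defined symmetrically.
\end{definition}
The next lemma is an operator form of the bounds of Nayak and Salzman~\cite{NS06}. We prove it in Appendix~\ref{app:leak}.
\begin{lemma}\label{lemma:leak}
Fix a protocol, a pure initial state of $Y$, and a time $j$. Let $\rho^x$ be the state of all of Bob's registers at time $j$ when Alice's input is $x$. Then there is an operator $\sigma$ with $\tr\,\sigma\le2^{\lambda_A}$ such that $\rho^x\preceq\sigma$ for every $x\in U$. The same holds with the parties exchanged.
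\end{lemma}

\subsection{Quantum-Proof Extractors}
For a map $L:\F^n\to\F^\ell$ and a family of states $\rho=(\rho^x)_{x\in U}$, define
$$\Delta(L,\rho):=\sum_{u\in\F^\ell}\Big\|\E_{x\in U}\big[(\mathbf 1[Lx=u]-2^{-\ell})\,\rho^x\big]\Big\|_1 .$$
This measures how far $Lx$ is from being uniform and independent of the side information $\rho^x$. We use Trevisan's extractor~\cite{Tre01}, which De, Portmann, Vidick and Renner~\cite{DPVR12} showed to be quantum-proof. Appendix~\ref{app:ext} verifies the linear instance that we need.
\begin{lemma}[\cite{Tre01,DPVR12}]\label{lemma:ext}
Let $\ell=\lceil\log^2n\rceil$. In time $n^{O(1)}$ one can construct $D=n^{O(1)}$ linear maps $L_1,\dots,L_D:\F^n\to\F^\ell$ with the following property. Let $U\subseteq\F^n$ be a subspace, and let $(\rho^x)_{x\in U}$ be states with $\rho^x\preceq\sigma$ for all $x$, where $\tr\,\sigma\le 2^{\dim U-k}$. Then
$$\E_{i}\big[\Delta(L_i,\rho)\big]\le n^{-5}.$$
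\end{lemma}

\section{Lower Bound for Quantum Circuits}\label{sec:circuits}
We begin with the definition of the hard function.
\begin{definition}\label{def:f}
Let $L_1,\dots,L_D$ be the maps from Lemma~\ref{lemma:ext}. For $z\in\F^n$, let $f(z)=1$ if there is an $i$ such that $L_i$ is surjective and $L_iz=0$. Otherwise let $f(z)=0$.
\end{definition}
The function $f$ is explicit, and a union bound gives
\begin{equation}\label{eq:sparse}
\Pr_{z\in\F^n}[f(z)=1]\le D2^{-\ell}\le 1/n .
\end{equation}
The rest of this section uses only the following property of $f$.
\begin{lemma}[main lemma]\label{lemma:main}
Let $U,V$ be subspaces with $U+V=\F^n$. If a protocol computes $f(x+y)$ with advantage $1/n$ on $U\times V$, then $\lambda_A>\dim U-k$ or $\lambda_B>\dim V-k$.
\end{lemma}
We postpone its proof to Section~\ref{sec:protocols} and first deduce the two theorems.
\begin{proof}[Proof of Theorem~\ref{thm:comm}]
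Apply Lemma~\ref{lemma:main} with $U=V=\F^n$. Both leakages are at most the total number of qubits sent, so this number exceeds $n-k$.
\end{proof}

For Theorem~\ref{thm:circuit} we also need a statement about graphs.
\begin{definition}
An \emph{$(n,t)$-graph} is a directed acyclic multigraph with $n$ input vertices and one advice vertex, all of in-degree zero, and $t$ gates of in-degree two. Out-degrees are arbitrary and may be zero. For a set $R$ of vertices, let $p(R)$ be the number of input vertices in $R$, and let $\In(R)$ and $\Out(R)$ be the numbers of edges that enter and leave $R$. Define
$$\gain(R):=2p(R)-\In(R)-3\,\Out(R).$$
\end{definition}
\begin{lemma}\label{lemma:graph}
There is a constant $C$ such that every $(n,t)$-graph with $t\le \frac74n-Cn/\log n$ has a set $R$ with $\gain(R)\ge2k$ and $p(R)\le8\sqrt n$.
\end{lemma}
Lemma~\ref{lemma:graph} is proved in Section~\ref{sec:graphs}.

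\begin{proof}[Proof of Theorem~\ref{thm:circuit}]
Consider a circuit of minimum size $s$ that computes $f$ with advantage $1/n$. Every gate has an outgoing wire, since otherwise we could delete it and let its predecessors discard its two inputs. Order the gates topologically and let
$$t_0:=\left\lfloor\tfrac74n-Cn/\log n\right\rfloor,\qquad t:=\min(s,t_0).$$
Let $G$ be the $(n,t)$-graph induced by the input vertices, the advice vertex and the first $t$ gates. Call a wire \emph{pending} if its tail is in $G$ but it is not an edge of $G$. Let $W$ be the number of pending wires. We claim that
\begin{equation}\label{eq:width}
W>n-25\sqrt n .
\end{equation}

Let $R$ be the set given by Lemma~\ref{lemma:graph} for $G$. Let $V$ be the span of the coordinates whose input vertices lie in $R$, and let $U$ be the span of the other coordinates. Then $\dim V=p(R)$, $\dim U=n-p(R)$ and $U+V=\F^n$. The following protocol runs the circuit on $x+y$, for $x\in U$ and $y\in V$.
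\begin{enumerate}
\item The parties process the vertices of $G$ in topological order. Bob handles those in $R$ and Alice handles the others. Each vertex is implemented by a unitary that uses fresh work qubits of its owner. Whenever an edge of $G$ joins vertices with different owners, its qubit is sent.
\item Alice sends all pending wires that she holds.
\item Bob applies the remaining gates and measures the output.
\end{enumerate}
Bob sends $\Out(R)$ qubits, all in Step 1, and Alice sends $\In(R)$ qubits in that step. Therefore
$$\lambda_B\le\min\big(2\,\Out(R),\ \Out(R)+\In(R)\big)\le\frac{\In(R)+3\,\Out(R)}{2}=p(R)-\frac{\gain(R)}2\le\dim V-k .$$
Lemma~\ref{lemma:main} now gives $\lambda_A>n-p(R)-k\ge n-9\sqrt n$. Since $\gain(R)>0$, we also have
$$\lambda_A\le W+\In(R)+\Out(R)\le W+2p(R)\le W+16\sqrt n.$$
This proves (\ref{eq:width}).

If $t=s$, then the output is the only pending wire, which contradicts (\ref{eq:width}). So $t=t_0$. Now add the remaining $s-t_0$ gates to $G$ one at a time. Each of them consumes two pending wires and creates at least one, and at the end one pending wire is left. Hence $s-t_0\ge W-1$, and
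$$s\ge t_0+n-25\sqrt n-1=\tfrac{11}4n-O(n/\log n).$$
\end{proof}

\section{Lower Bound for Quantum Protocols}\label{sec:protocols}
Here we prove Lemma~\ref{lemma:main}. We use the following form of the quantum cut-and-paste lemma~\cite{JRS03,NT17}, whose proof is included at the end of the section.
\begin{lemma}\label{lemma:cut}
Fix a protocol with $T$ rounds, pure states $\xi^0,\xi^1$ of $X$, and pure states $\zeta^0,\zeta^1$ of $Y$. For $a,b\in\{0,1\}$, consider the run that starts from $\xi^a\otimes\zeta^b$. Let $\acc^{ab}$ be its acceptance probability, and let $\alpha_j^{ab}$ and $\beta_j^{ab}$ be the reduced states of Alice and Bob at time $j$. Define
$$h_j:=\norm{\beta_j^{00}-\beta_j^{10}}_1^{1/2},\qquad h'_j:=\norm{\alpha_j^{00}-\alpha_j^{01}}_1^{1/2}.$$
Then $|\acc^{01}-\acc^{11}|\le2\sum_{j=1}^T(h_j+h'_j)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lemma:main}]
Suppose that a protocol computes $f(x+y)$ with advantage $1/n$, while $\lambda_A\le\dim U-k$ and $\lambda_B\le\dim V-k$. The number of qubits that a party sends is at most its leakage, so $T\le2n+1\le3n$.

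\paragraph{Choosing a seed.}
Let $\rho_j^x$ be Bob's state at time $j$ when Alice has input $x$ and $Y$ starts in the uniform superposition over $V$. Let $\tilde\rho_j^{\,y}$ be Alice's state at time $j$ when Bob has input $y$ and $X$ starts in the uniform superposition over $U$. These states do not involve a seed. By Lemma~\ref{lemma:leak}, each of the $2T$ families $\rho_j,\tilde\rho_j$ satisfies the hypothesis of Lemma~\ref{lemma:ext}. So we can fix $i$ such that $\delta_j:=\Delta(L_i,\rho_j)$ and $\delta'_j:=\Delta(L_i,\tilde\rho_j)$ satisfy
\begin{equation}\label{eq:seed}
\sum_{j=1}^T(\delta_j+\delta'_j)\le 2Tn^{-5}<1 .
\end{equation}
If $L_i(U)$ were a proper subspace of $\F^\ell$, then taking traces would give $\delta_1\ge\sum_u|\Pr_x[L_ix=u]-2^{-\ell}|\ge1$. Hence $L_i(U)=\F^\ell$, and likewise $L_i(V)=\F^\ell$. In particular, $L_i$ is surjective.

\paragraph{Conditioning on the extracted strings.}
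For $u,v\in\F^\ell$, let $\xi(u)$ be the uniform superposition over $\{x\in U:L_ix=u\}$, and let $\zeta(v)$ be the uniform superposition over $\{y\in V:L_iy=v\}$. For the run from $\xi(u)\otimes\zeta(v)$, write $\acc(u,v)$ for the acceptance probability and $\alpha_j(u,v),\beta_j(u,v)$ for the reduced states.

Let $\beta_j(u):=\E[\rho_j^x\mid L_ix=u]$. Since Alice keeps $X$ and uses it only as a control, this is Bob's state when $X$ starts in $\xi(u)$ and $Y$ starts in the uniform superposition over $V$. The definition of $\Delta$ gives $\delta_j=\E_u\norm{\beta_j(u)-\E_c\beta_j(c)}_1$.

Now let Bob measure $L_iy$ on his register $Y$. This measurement commutes with the protocol, so it maps $\beta_j(u)$ to $\E_v\beta_j(u,v)$. The terms for different $v$ lie in orthogonal subspaces that do not depend on $u$. By monotonicity of the trace distance and the triangle inequality,
\begin{equation}\label{eq:bob}
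\E_{u,c,v}\norm{\beta_j(u,v)-\beta_j(c,v)}_1\le\E_{u,c}\norm{\beta_j(u)-\beta_j(c)}_1\le2\delta_j .
\end{equation}
Exchanging the parties gives
\begin{equation}\label{eq:alice}
\E_{u,v,c}\norm{\alpha_j(u,v)-\alpha_j(u,c)}_1\le2\delta'_j .
\end{equation}

\paragraph{Equal strings versus independent strings.}
Apply Lemma~\ref{lemma:cut} with $\xi^0=\xi(u)$, $\xi^1=\xi(c)$, $\zeta^0=\zeta(v)$ and $\zeta^1=\zeta(c)$, and average over independent uniform $u,v,c$. By (\ref{eq:seed}), (\ref{eq:bob}), (\ref{eq:alice}) and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:close}
\Big|\E_{u,c}\acc(u,c)-\E_c\acc(c,c)\Big|\le2\sum_{j=1}^T\Big(\sqrt{2\delta_j}+\sqrt{2\delta'_j}\Big)\le2\sqrt{2T\cdot4Tn^{-5}}\le18n^{-3/2}.
\end{equation}
The number $\acc(u,v)$ is the average acceptance probability over classical inputs with $L_ix=u$ and $L_iy=v$. If $u=v$, then all these inputs have $f(x+y)=1$. Hence $\E_c\acc(c,c)\ge1/2+1/n$.

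On the other hand, $\E_{u,c}\acc(u,c)$ is the acceptance probability on a uniform pair in $U\times V$. For such a pair, $x+y$ is uniform in $\F^n$. By (\ref{eq:sparse}) this probability is at most $(1/2-1/n)+1/n=1/2$. So the left side of (\ref{eq:close}) is at least $1/n$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:cut}]
Let $\psi_j^{ab}$ be the global state at time $j$. By Lemma~\ref{lemma:uhlmann}, there are unitaries $A_j$ on Alice's registers and $B_j$ on Bob's registers at time $j$ such that
$$A_j\psi_j^{00}\approx_{h_j}\psi_j^{10},\qquad B_j\psi_j^{00}\approx_{h'_j}\psi_j^{01}.$$
Let $e_j:=\norm{A_jB_j\psi_j^{00}-\psi_j^{11}}$, and put $e_0=h_0=h'_0=0$. We show that
\begin{equation}\label{eq:recursion}
e_j\le e_{j-1}+(h_{j-1}+h'_{j-1})+(h_j+h'_j).
\end{equation}
This inequality is symmetric in the two parties, so we may assume that $j=1$ or that Alice is the sender in round $j-1$. Then there is a unitary $B$ on Bob's registers at time $j$ with
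$$B\psi_j^{00}\approx_{h'_{j-1}}\psi_j^{01},\qquad B\psi_j^{10}\approx_{e_{j-1}+h_{j-1}}\psi_j^{11}.$$
Indeed, if $j=1$, then each state is a product of a vector that depends on $a$ and a vector that depends on $b$, and both relations can be made exact. If $j>1$, then $B_{j-1}$ satisfies both relations at time $j-1$. Bob still holds all the qubits it acts on, so we can extend it by the identity on the new qubit and conjugate it by Bob's unitary in round $j$.

Since $A_j$ commutes with $B$,
$$A_jB_j\psi_j^{00}\approx_{h'_j}A_j\psi_j^{01}\approx_{h'_{j-1}}A_jB\psi_j^{00}=BA_j\psi_j^{00}\approx_{h_j}B\psi_j^{10}\approx_{e_{j-1}+h_{j-1}}\psi_j^{11},$$
which is (\ref{eq:recursion}). Summing over $j$ gives
$$\norm{A_T\psi_T^{01}-\psi_T^{11}}\le h'_T+e_T\le2\sum_{j=1}^T(h_j+h'_j).$$
The lemma follows because $A_T$ does not affect Bob's final measurement.
\end{proof}

\section{Bottlenecks in Small Circuits}\label{sec:graphs}
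It remains to prove Lemma~\ref{lemma:graph}. The argument is purely combinatorial. Deducing a size bound from the expansion of small sets is in the spirit of the lower bound for superconcentrators by Lev and Valiant~\cite{LV83}.

\subsection{Weights and Messages}
Let $G$ be an $(n,t)$-graph. Merge every input vertex of degree exactly one into the gate that it feeds, deleting the edge between them, and call the result $H$. We identify a set of vertices of $H$ with the corresponding set in $G$. Thus $p$ counts the merged inputs as well, and each vertex of $H$ accounts for at most two inputs.

Let $d(v)$ be the total degree of $v$ in $H$, and define its \emph{weight} to be $w(v):=\gain(\{v\})+4$. A gate with $p$ merged inputs and $o$ outgoing edges has degree $2-p+o$ and weight $2+3p-3o$. We also assign to each vertex a \emph{charge} $\kappa(v)$. In terms of $d=d(v)$, these quantities are as follows.
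\begin{center}
\begin{tabular}{l|ccc}
 & gate & unmerged input & advice\\\hline
$w(v)$ & $8-3d$ & $6-3d$ & $4-3d$\\
$\kappa(v)$ & $20-7d$ & $14-7d$ & $-7d$
\end{tabular}
\end{center}
Let $e(R)$ be the number of edges of $H$ inside $R$. Each such edge costs $3+1$ in the gains of its two endpoints, and nothing in the gain of $R$. Therefore
\begin{equation}\label{eq:gain}
\gain(R)=\sum_{v\in R}(w(v)-4)+4e(R).
\end{equation}
If $n_1$ inputs were merged, then $H$ has $2t-n_1$ edges, and so
\begin{equation}\label{eq:charge}
\sum_v\kappa(v)=20t+14(n-n_1)-14(2t-n_1)=14n-8t .
\end{equation}
From now on we ignore the directions of the edges.

Let $r:=\lfloor\frac14\log_{20}n\rfloor$. Call a vertex \emph{light} if it has degree at most $20$ and is not the advice vertex. A \emph{bottleneck} is a set of at most $20^r\le n^{1/4}$ light vertices with positive gain. Fix a maximal family $\mathcal B$ of pairwise disjoint bottlenecks. A vertex is \emph{covered} if it lies in a member of $\mathcal B$, and \emph{active} if it is light and not covered. By maximality, no bottleneck consists only of active vertices.

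For an edge $e$ with endpoints $u$ and $v$, we define the \emph{message} $m_j(e,v)$ that $v$ receives along $e$ in iteration $j$. Let $m_0(e,v):=0$ and
$$m_{j+1}(e,v):=\begin{cases}\max\Big(0,\ w(u)+\sum_{e'\ni u,\ e'\ne e}m_j(e',u)\Big)&\text{if $u$ is active,}\\[2pt]0&\text{otherwise.}\end{cases}$$
All messages are nonnegative integers. Let $\phi(m):=\lfloor3m/2\rfloor$, and define
$$\net_j(v):=\sum_{e\ni v}\Big(\phi\big(m_{j+1}(e,v_e)\big)-\phi\big(m_j(e,v)\big)\Big),$$
where $v_e$ is the other endpoint of $e$. We need two facts about these quantities.
\begin{claim}\label{claim:bounded}
For $0\le j\le r$, every message $m_j(e,v)$ is at most $4$.
\end{claim}
\begin{claim}\label{claim:net}
For $0\le j<r$, we have $\net_j(v)\ge\kappa(v)-20$ if $v$ is covered, and $\net_j(v)\ge\kappa(v)$ otherwise.
\end{claim}
We first show that they imply the lemma.
\begin{proof}[Proof of Lemma~\ref{lemma:graph}]
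Suppose that $|\mathcal B|\ge2k$, and let $R$ be the union of $2k$ members of $\mathcal B$. By (\ref{eq:gain}), the gain of a disjoint union is at least the sum of the gains. Gains are integers, so $\gain(R)\ge2k$. Also $p(R)\le2\cdot2k\cdot n^{1/4}\le8\sqrt n$, as required.

Now suppose that $|\mathcal B|<2k$. Then at most $4\sqrt n$ vertices are covered. Let $\Phi_j:=\sum_v\sum_{e\ni v}\phi(m_j(e,v))$. By Claim~\ref{claim:net} and (\ref{eq:charge}), for every $j<r$,
$$\Phi_{j+1}-\Phi_j=\sum_v\net_j(v)\ge14n-8t-80\sqrt n .$$
We have $\Phi_0=0$. Since $H$ has at most $2t$ edges and $\phi(4)=6$, Claim~\ref{claim:bounded} gives $\Phi_r\le24t\le42n$. Hence
$$8Cn/\log n\le14n-8t\le80\sqrt n+42n/r .$$
As $r=\Omega(\log n)$, this is false when $C$ is a large enough constant.
\end{proof}

\subsection{Proofs of the Claims}
\begin{proof}[Proof of Claim~\ref{claim:bounded}]
An \emph{unfolding} is a rooted tree with a map that sends its nodes to active vertices and its edges to edges of $H$. The map must preserve incidence, and must send the edges at any one node to distinct edges of $H$. The weight of an unfolding is the sum, over its nodes, of the weights of their images.

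Let $u$ be active and let $S$ be a set of edges at $u$. We show by induction on $j$ that there is an unfolding of depth at most $j$ and weight $w(u)+\sum_{e\in S}m_j(e,u)$, whose root maps to $u$ and whose root edges map into $S$. For $j=0$, take a single node. For $j>0$, consider each $e\in S$ with $m_j(e,u)>0$. Its other endpoint is active, and induction gives an unfolding of weight $m_j(e,u)$ and depth at most $j-1$ that is rooted there and does not use $e$ at its root. Attach these unfoldings to a new root over $u$.

So every positive message in iterations $1,\dots,r$ is the weight of an unfolding of depth less than $r$. Suppose that such an unfolding has weight at least $5$. It has $N\le20^r$ nodes, because active vertices are light. Let $\mu(v)$ be the number of nodes over $v$, and let $R_h:=\{v:\mu(v)\ge h\}$ for $h\ge1$. At most $\min(\mu(u),\mu(v))$ edges of the tree lie over any given edge between $u$ and $v$. Hence $\sum_he(R_h)\ge N-1$, and (\ref{eq:gain}) gives
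$$\sum_{h\ge1}\gain(R_h)\ge\sum_v\mu(v)(w(v)-4)+4(N-1)=\sum_v\mu(v)w(v)-4\ge1 .$$
Some $R_h$ therefore has positive gain. It consists of at most $N$ active vertices, which contradicts the maximality of $\mathcal B$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:net}]
Write $d=d(v)$, $w=w(v)$, $\kappa=\kappa(v)$ and $\net=\net_j(v)$.

An inactive vertex sends only zeros, so $\net\ge-6d$ by Claim~\ref{claim:bounded}. This is at least $\kappa$ for the advice vertex. For any other vertex it is at least $\kappa+d-20$. That is enough both when $v$ is covered and when $d>20$.

Now let $v$ be active. Then $w\le4$, since $\{v\}$ is not a bottleneck. This rules out gates with $d\le1$ and inputs with $d=0$. Inputs with $d=1$ were merged, so $d\ge2$. Let $a_1,\dots,a_d$ be the messages that $v$ receives in iteration $j$, and let $M$ be their sum. The messages that $v$ sends in iteration $j+1$ are $b_h=\max(0,\,w+M-a_h)$, for $h=1,\dots,d$. In particular,
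\begin{equation}\label{eq:sent}
\sum_hb_h\ge\max\big(0,\ (d-1)M+dw\big).
\end{equation}

\emph{Case 1: $d=2$.} For an input we have $w=0$ and $(b_1,b_2)=(a_2,a_1)$, so $\net=0=\kappa$. For a gate we have $w=2$ and $(b_1,b_2)=(a_2+2,a_1+2)$. Since $\phi(m+2)=\phi(m)+3$, we get $\net=6=\kappa$.

\emph{Case 2: $v$ is a gate and $d=3$.} Here $w=\kappa=-1$. If $M\ge4$, we use (\ref{eq:sent}) and the bounds $(3m-1)/2\le\phi(m)\le3m/2$ to get
$$\net\ge\tfrac32(2M-3)-\tfrac32-\tfrac32M=\tfrac32M-6\ge0 .$$
If $M\le3$, then up to order the possibilities are the following.
\begin{center}
\begin{tabular}{c|ccccccc}
$a_1,a_2,a_3$ & $0,0,0$ & $1,0,0$ & $1,1,0$ & $2,0,0$ & $1,1,1$ & $2,1,0$ & $3,0,0$\\
$b_1,b_2,b_3$ & $0,0,0$ & $0,0,0$ & $0,0,1$ & $0,1,1$ & $1,1,1$ & $0,1,2$ & $0,2,2$\\\hline
$\net$ & $0$ & $-1$ & $-1$ & $-1$ & $0$ & $0$ & $2$
\end{tabular}
\end{center}

\emph{Case 3: $v$ is a gate with $d\ge4$, or an input with $d\ge3$.} Here $w<0$. By (\ref{eq:sent}) and the bounds $m\le\phi(m)\le3m/2$,
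$$\net\ge\max\big(0,\ (d-1)M+dw\big)-\tfrac32M .$$
Since $d-1>3/2$, the right side is smallest at $M=-dw/(d-1)$. So $\net\ge\frac{3dw}{2(d-1)}$. For a gate this gives
$$\net-\kappa\ge\frac{3d(8-3d)}{2(d-1)}-(20-7d)=\frac{5(d-2)(d-4)}{2(d-1)}\ge0,$$
and for an input it gives
$$\net-\kappa\ge\frac{3d(6-3d)}{2(d-1)}-(14-7d)=\frac{(d-2)(5d-14)}{2(d-1)}\ge0 .$$
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lemma:leak}}\label{app:leak}
We construct one operator for each term in $\lambda_A=\min(2a,\,a+b')$.

For the first term, start with $\sigma$ equal to Bob's initial state, and maintain $\rho^x\preceq\sigma$ for all $x$. Alice's unitaries do not change $\rho^x$. When Bob applies a unitary or sends a qubit, apply the same conjugation or partial trace to $\sigma$. This preserves both the inequality and $\tr\,\sigma$. When Alice sends a qubit, let $\hat\rho^x$ be Bob's new state. Averaging over the four Pauli operators on the new qubit turns $\hat\rho^x$ into $\rho^x\otimes I/2$. Hence $\hat\rho^x\preceq2\rho^x\otimes I\preceq2\sigma\otimes I$, and the trace grows by a factor of $4$. So the trace never exceeds $2^{2a}$.

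For the second term, maintain a subspace $K$ of Bob's space that contains the support of every $\rho^x$. Initially $\dim K=1$, and unitaries do not change the dimension. When Alice sends a qubit, replace $K$ by $K\otimes\mathbb C^2$. When Bob sends a qubit, replace $K$ by the span of the vectors $(I\otimes\langle c|)\psi$, for $\psi\in K$ and $c\in\{0,1\}$. In both cases the dimension at most doubles. So up to and including Alice's last message, we can take $\sigma$ to be the projector onto $K$, which has trace at most $2^{a+b'}$. After that message, update $\sigma$ as in the previous paragraph, which no longer changes its trace. \qed

\section{Proof of Lemma~\ref{lemma:ext}}\label{app:ext}
The proof follows~\cite{DPVR12}, and its last step uses the pretty good measurement as in K\"onig and Terhal~\cite{KT08}.

\paragraph{Construction.}
By~\cite{NN93}, there is an explicit $g:\{0,1\}^m\to\F^n$ with $m=O(\log n)$ such that $|\E_\omega(-1)^{\langle g(\omega),z\rangle}|\le n^{-12}$ for every $z\ne0$.

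We also need a design~\cite{NW94}: sets $S_1,\dots,S_\ell$ of size $m$ in a universe of size $cm$, with pairwise intersections of size at most $\frac18\log n$. Divide the universe into $m$ blocks of size $c$ and pick one random element from each block. The resulting set meets a fixed set of this form in more than $\frac18\log n$ elements with probability at most $2^mc^{-(\log n)/8}$. This is less than $1/\ell$ for a large enough constant $c$. So the design can be found greedily among the $c^m=n^{O(1)}$ candidates.

For each of the $D=2^{cm}$ seeds $i\in\{0,1\}^{cm}$, let the $j$-th bit of $L_ix$ be $\langle g(i|_{S_j}),x\rangle$.

\paragraph{Reduction to one bit.}
Replacing the output bits by uniform bits one at a time gives
$$\Delta(L_i,\rho)\le\sum_{j=1}^\ell\Delta_j(i),\qquad \Delta_j(i):=\sum_{u\in\F^{j-1}}\Big\|\E_{x\in U}\big[\mathbf 1[(L_ix)_{<j}=u]\,(-1)^{(L_ix)_j}\rho^x\big]\Big\|_1 .$$
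Fix $j$ and the bits of $i$ outside $S_j$, and let $\omega=i|_{S_j}$. For a given $x$, each of the first $j-1$ output bits depends on at most $\frac18\log n$ bits of $\omega$. Let $h(x)$ be the list of the truth tables of these $j-1$ functions. It has a fixed length of at most $\ell n^{1/8}$ bits. Put $\tau^x:=\rho^x\otimes|h(x)\rangle\langle h(x)|$, so that $\tau^x\preceq\sigma\otimes I$. Since $h(x)$ and $\omega$ determine $(L_ix)_{<j}$, the triangle inequality gives
$$\Delta_j(i)\le\norm{M_\omega}_1,\qquad M_\omega:=\E_{x\in U}\big[(-1)^{\langle g(\omega),x\rangle}\tau^x\big].$$

\paragraph{The one-bit bound.}
Let $\tau:=\E_x\tau^x$, and take inverses on its support. Apply H\"older's inequality with exponents $4,2,4$ to $M_\omega=\tau^{1/4}(\tau^{-1/4}M_\omega\tau^{-1/4})\tau^{1/4}$. This gives
$$\norm{M_\omega}_1^2\le\tr\big(\tau^{-1/2}M_\omega\tau^{-1/2}M_\omega\big)=\sum_{x,x'\in U}(-1)^{\langle g(\omega),x+x'\rangle}q(x,x'),$$
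where $q(x,x'):=\tr(P_x\tau^{x'})/|U|$ and $P_x:=\tau^{-1/2}\tau^x\tau^{-1/2}/|U|$. The operators $P_x$ are positive semidefinite, and they sum to the projector onto the support of $\tau$. Hence $q$ is a probability distribution, and
$$\sum_xq(x,x)\le\frac{\tr(\sigma\otimes I)}{|U|}\le2^{-k+\ell n^{1/8}}\le n^{-12}.$$
After averaging over $\omega$, the terms with $x\ne x'$ contribute at most $n^{-12}$, by the choice of $g$. So $\E_\omega\norm{M_\omega}_1\le\sqrt2\,n^{-6}$. Summing over $j$, we conclude that $\E_i\Delta(L_i,\rho)\le\sqrt2\,\ell n^{-6}\le n^{-5}$. \qed

\end{document}
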